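# A Dichotomy for Refuting Random CSP with Sum-of-Squares and Gaussian Elimination

Claude

*Autonomous unpublished manuscript*

**Abstract.** Which random constraint satisfaction problems remain hard to refute when sum-of-squares (SoS) may also use Gaussian elimination? Chan, d'Orsi and Xu showed that pairwise independence decides hardness for SoS alone. That condition cannot describe efficient algorithms in general, because 3-XOR satisfies it. For algebraic reasoning only sufficient conditions were known, starting with the immunity of Alekhnovich and Razborov (FOCS 2001).

We find the necessary and sufficient condition, for every finite CSP at constant density, in three systems: polynomial calculus over any field, cohomological consistency, and a hierarchy in which cohomological consistency and SoS prune each other's local solutions. In each system, either a constant level refutes or a linear level is needed. As an application, we obtain optimal polynomial calculus degree bounds for every nontrivial case of approximate graph homomorphism.

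Our lower bounds come from an extension theorem for signed local distributions, which takes the place of the usual monomial-order argument.

## 1 Introduction

A $k$-CSP $(D,\mathcal R)$, with $k\ge2$, is a finite domain together with a nonempty set of $k$-ary relations. Unless one value satisfies every relation, a random instance with $n$ variables and $\Delta n$ constraints is unsatisfiable for large $\Delta$. The refutation problem asks for a certificate of this fact. Its presumed difficulty underlies Feige's hypothesis [Fei02] and is closely tied to the security of Goldreich's generator [Gol00].

Known refutations come from two sources. The first is semidefinite programming. Building on [AOW15, BCK15, KMOW17], Chan, d'Orsi and Xu [CDX26] determined its power: at large constant density, a random CSP is hard for SoS exactly when it is *pairwise independent*. This means that, for some distribution $\nu$ on $D$, every relation supports a distribution whose two-coordinate marginals all equal $\nu\otimes\nu$. We call such a distribution *pairwise $\nu$-independent*.

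The second source is linear algebra over finite fields or the integers. It is captured by polynomial calculus [CEI96] and by cohomological consistency [ÓC22]. Here the picture has been incomplete. As noted in [CDX26], exact conditions were known only for SoS and for bounded width. The two sources can also help each other, since a value excluded by one may expose structure to the other.

We determine the exact condition for both algebraic systems, and for the *combined hierarchy* that alternates cohomological consistency with SoS (Section 3.2). Three properties of a subdomain are involved.

**Definition 1.1.** Let $\emptyset\ne E\subseteq D$, and write $R_E=R\cap E^k$.

1. A *step* $(R,i,i')$, with $i\ne i'$, can take $a$ to $b$ if some tuple of $R_E$ has $a$ in position $i$ and $b$ in position $i'$. The set $E$ is **null-constraining** with length $\ell\geq1$ if every sequence of $\ell$ steps can take every $a\in E$ to every $b\in E$.
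2. For a field $\mathbb F$, the set $E$ is **$\mathbb F$-free** if the following holds for every $R$: whenever $f_1,\dots,f_k:E\to\mathbb F$ satisfy $\sum_i f_i(a_i)=0$ on $R_E$, all $f_i$ are constant. It is **$\mathbb Z$-free** if it is $\mathbb F_p$-free for every prime $p$.
3. The set $E$ is **independently generated** if every $R_E$ supports a pairwise $\nu$-independent distribution for a common $\nu$, and there is a chain $\operatorname{supp}\nu=E_0\subseteq\dots\subseteq E_h=E$ with the following property. For every $a\in E_{j+1}$, every $R$ and every position $i$, some tuple of $R$ has $a$ in position $i$ and all other entries in $E_j$.

The third property implies the first (Lemma 3.2). A *witness* for a system is a subdomain with the properties in its row.

| System | Witness |
|---|---|
| Polynomial calculus over $\mathbb F$ | null-constraining and $\mathbb F$-free |
| Cohomological consistency | null-constraining and $\mathbb Z$-free |
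| Combined hierarchy | independently generated and $\mathbb Z$-free |

For polynomial calculus, "level" means degree.

### 1.1 Our Lower Bound Results

**Theorem 1.2.** *Suppose $E$ is a witness for one of the three systems, and is null-constraining with length $\ell$. For every $\Delta>0$ there is $c>0$ such that, except with probability $o_n(1)$, a random instance of density $\Delta$ satisfies one of the following:*

- *it contains a cycle of length less than $\ell$ that has no solution in $E$;*
- *the system does not refute it at level $cn$.*

Short cycles can be unsatisfiable, so the first alternative cannot be dropped. They are absent with probability bounded away from zero, and the first alternative never occurs when $\ell\le2$. For polynomial calculus, degree $\Omega(n)$ implies size $2^{\Omega(n)}$ [IPS99].

**Corollary 1.3.**

1. *Let $G$ be a nonbipartite graph and $H$ a loopless graph. For all large $n$, some $n$-vertex graph has no homomorphism to $H$, yet refuting a homomorphism to $G$ needs level $\Omega(n)$. This holds for cohomological consistency and for polynomial calculus over every field.*
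2. *For the predicate $x_1\oplus x_2\oplus x_3\oplus x_4x_5$ and any linear stretch, all three systems need level $\Omega(n)$, with high probability, to certify that a random string lies outside the image of Goldreich's generator.*
3. *Random equations $xyz=g$ over a finite group, with uniformly random right-hand sides, need linear level in the combined hierarchy at every constant density if and only if the group is perfect.*

Part 1 gives the polynomial calculus bound for approximate graph homomorphism asked for in [CGP26, Section 8]; see also [CDX26, Section 1.3].

### 1.2 Our Upper Bound Results

**Theorem 1.4.** *Suppose the CSP has no witness for one of the three systems. Then there are constants $r$ and $\Delta_0$ such that, for every fixed $\Delta\ge\Delta_0$, the system refutes a random instance at level $r$ except with probability $o_n(1)$.*

Together, Theorems 1.2 and 1.4 give a dichotomy with a decidable criterion. We conjecture that the last row of the table is also the criterion for polynomial-time refutation at constant density. We do not prove this.

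Our results concern constant density. The constant $c$ decays rapidly with $\Delta$, and we do not obtain an analogue of the degree–density tradeoff in [KMOW17, CDX26].

### 1.3 Related Work

The null-constraining condition comes from work on resolution and bounded width [CM13, CN25]. Being $\mathbb Z$-free is the absence of an *abelian embedding*, a notion introduced by Bhangale, Khot and Minzer [BKM22] for satisfiable CSPs. The chain in Definition 1.1(3) appears to be new, and it cannot be dropped (Appendix B).

Earlier algebraic lower bounds for random instances assume one of the following:

- the formula is a random CNF or a system of parity constraints [BI99];
- the constraints imply no polynomial of small degree [AR01, AL18];
- the CSP is null-constraining and *lax*, meaning that each coordinate can be made irrelevant by fixing the others [CN25, CGP26];
- the problem is graph coloring [CRNPR23, CGP26].

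Laxness implies $\mathbb Z$-freeness, but the relations in Corollary 1.3 need not be lax. Lower bounds for other combinations of convex and affine relaxations appear in [CNP24, CN25, CDX26]. Cohomological consistency has also been proposed as a uniform algorithm for tractable CSPs; see [BHZ26].

**Organization.** Section 2 outlines the ideas, and Section 3 fixes definitions. We prove Theorem 1.4 in Section 4 and Theorem 1.2 in Section 5. The appendices contain the random hypergraph estimates and the examples.

## 2 Techniques

### 2.1 Refutation

Suppose a constant fraction of the variables is confined to a subdomain $E$ that is not a witness. We show that fixing a few variables confines a constant fraction to a smaller subdomain. After $|D|$ rounds no value remains.

For SoS we start from the global correlation rounding argument of [BRS11, CDX26], which produces an almost pairwise independent distribution. We also need this distribution to give constant mass to certain sets of values. A reweighting step ensures this for all those sets at once.

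### 2.2 Lower Bounds

As in [AR01, CM13, KMOW17, CNP24], we assign to each small set of variables a closure, and work with local solutions on closed sets. We want to extend signed distributions from the proper closed subsets of a set $A$ to $A$ itself.

The difficulty lies in long paths. A closed set must be allowed to omit a long path, or closures would not be small. If every long path may be omitted, the omitted paths overlap and the resulting linear conditions interact. The monomial-order method avoids this by reducing each variable to lower ones. For the CSPs considered here, a value can influence variables several steps away, and we do not know how to keep the resulting closures small.

We instead allow only *arches* to be omitted. An arch is a long path whose inner variables have larger indices than both of its ends. Two arches cannot cross, and most very long paths contain one. The extension problem then splits into a tensor product of problems on single paths, and the witness conditions solve each of these. An ordering of the variables is also used, in a different way, in [CRNPR23].

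For SoS we use the local distributions of [CDX26]. On our closed sets, a short conditional independence argument proves positivity, even after an arbitrary local solution is pinned.

## 3 Preliminaries

### 3.1 Notations and CSP

The variables are $[n]$, with their natural order. We use the model of [CDX26]. Each $k$-subset carries a constraint independently with probability $\Delta n/\binom nk$. Its variables are ordered uniformly at random, and its relation is drawn from a fixed distribution $\rho$ with support $\mathcal R$. "Whp" means with probability $1-o_n(1)$.

For a set $K$ of constraints, $V(K)$ is its set of variables. For a set $A$ of variables, $\mathcal C[A]$ is the set of constraints inside $A$. A *solution on $A$* is an assignment to $A$ that satisfies $\mathcal C[A]$. A *cycle* of length $t\ge2$ consists of $t$ constraints in cyclic order, joined at $t$ distinct variables, with no other variable repeated.

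Throughout, $\mathbb K$ is $\mathbb Z$ or a field. A *measure* on a finite set $X$ is an element of $\mathbb K^X$. Mass, marginals and point masses $\delta_s$ have their usual meaning.

**Lemma 3.1.** *If $E$ is $\mathbb K$-free and $R_E\ne\emptyset$, then any $k$ measures on $E$ of equal mass are the marginals of a measure on $R_E$.*

*Proof.* The equal-mass tuples form a direct summand of $(\mathbb K^E)^k$. If the marginal map were not onto this summand, a nonzero functional on it would vanish on the image. The functional takes values in $\mathbb K$, or in some $\mathbb F_p$ when $\mathbb K=\mathbb Z$. It is given by functions $f_i$ with $\sum_i f_i(a_i)=0$ on $R_E$. These must be constants with sum zero, so the functional is zero, a contradiction. ∎

Call a nonempty $B\subseteq E$ *persistent* if each $a\in B$ has a pair $(R_a,i_a)$ such that every tuple of $(R_a)_E$ with $a$ in position $i_a$ has another entry in $B$.

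**Lemma 3.2.**

1. *An independently generated $E$ is null-constraining with length $2h+1$.*
2. *Suppose every $R_E$ supports a pairwise $\nu$-independent distribution, and $\nu(B)>0$ for every persistent $B$. Then $E$ is independently generated.*

*Proof.* (1) Any $h$ steps can take a given value into $E_0$, or take some value of $E_0$ to a given value. Any single step can connect any two values of $E_0$.

(2) Starting from $E_0=\operatorname{supp}\nu$, let $E_{j+1}$ consist of all values that meet the requirement of Definition 1.1(3) over $E_j$. The given distributions show $E_0\subseteq E_1$, so the chain increases. If it stopped short of $E$, the remaining values would form a persistent set of mass zero. ∎

### 3.2 Hierarchies

A *local system* of level $r\ge k$ is a nonempty family $\mathcal S$ of solutions on sets of at most $r$ variables, closed under restriction. Write $\mathcal S(U)$ for its members with domain $U$.

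A *$\mathbb K$-section* assigns a measure $\phi_U$ on $\mathcal S(U)$ to each $U$ with $|U|\le r$, consistently with marginals. It defines a linear functional $\widetilde{\mathbb E}$ on sums of functions of at most $r$ variables. A *pseudo-distribution* is a nonnegative real section of mass one such that $\widetilde{\mathbb E}f^2\ge0$ whenever $f$ is a sum of functions of at most $r/2$ variables.

The system is *$\mathbb K$-stable* if every $s\in\mathcal S(U)$ has a $\mathbb K$-section with $\phi_U=\delta_s$. It is *SoS-stable* if every $s$ has such a pseudo-distribution. In a stable system, each member extends to every larger set of at most $r$ variables.

- **Cohomological consistency** refutes at level $r$ if there is no $\mathbb Z$-stable system of level $r$.
- **The combined hierarchy** refutes at level $r$ if no system of level $r$ is both $\mathbb Z$-stable and SoS-stable.

In both cases, the largest such system is found by repeatedly deleting members that fail the test. This takes $n^{O(r)}$ time, subject to the usual caveat on solving semidefinite programs exactly.

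*Conditioning* on $s\in\mathcal S(U)$ gives the system $\{t:s\cup t\in\mathcal S\}$, truncated to level $r-|U|$. It is stable in the same senses as $\mathcal S$. Indeed, take a section that is a point mass at $s\cup t$, and use the measures $t'\mapsto\phi(s\cup t')$. Stability also passes to induced subinstances.

**Polynomial calculus** has variables $x_{v,a}$. Its axioms are $\sum_a x_{v,a}-1$, $x_{v,a}^2-x_{v,a}$, $x_{v,a}x_{v,b}$ for $a\ne b$, and $\prod_i x_{v_i,a_i}$ for every forbidden tuple of a constraint. A refutation derives $1$ by linear combinations and multiplication by variables.

**Lemma 3.3.** *If there is no refutation of degree $2r$ over $\mathbb F$, then there is an $\mathbb F$-stable system of level $r$.*

*Proof.* Let $x_s$ be the monomial of an assignment $s$. Let $\mathcal S$ contain those $s$, on at most $r$ variables, for which $x_s$ is not derivable in degree $2r$. This is a local system. For $s\in\mathcal S(U)$, choose a functional $\lambda$ that vanishes on all derivable polynomials and has $\lambda(x_s)=1$. Then $\phi_W(t)=\lambda(x_sx_t)$ is a section with $\phi_U=\delta_s$. ∎

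## 4 Refutation

Put $\beta=2^{-|D|-2}$, $\alpha=\beta^{|D|}$ and $d_0=8k/\alpha$. Let $M_{uv}$ count the constraints containing both $u$ and $v$, with $M_{vv}=0$. Let $J$ be the all-ones matrix. The next lemma is proved in Appendix A.

**Lemma 4.1.** *For every $\varepsilon>0$ and every sufficiently large constant $\Delta$, the following hold whp.*

- **(D)** *For all $R$ and all $X_1,\dots,X_k\subseteq[n]$, the number of $R$-constraints in $X_1\times\dots\times X_k$ is within $\varepsilon\Delta n$ of $\Delta n\,\rho(R)\prod_i(|X_i|/n)$.*
- **(S)** *Restricted to the variables of degree at most $d_0\Delta$, the matrix $M-\frac{k(k-1)\Delta}{n}J$ has spectral norm at most $\varepsilon\Delta$.*

In this section, "stable" refers to the system under consideration. For polynomial calculus we may replace $\mathbb F$ by its prime field. Freeness is a rank condition on an integer matrix, and a refutation over a subfield remains valid.

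Consider a stable system on a variable set $U$, with all values in $E$. It *shrinks* if, after conditioning on at most $|D|$ variables, some $\beta|U|$ variables have all their values in one proper subset of $E$.

**Lemma 4.2.** *There are constants $\varepsilon$ and $r_0$ with the following property. Suppose (D) and (S) hold, $E$ is not a witness, and $|U|\ge\alpha n$. Then every stable system of level at least $r_0$ on $U$, with values in $E$, shrinks.*

*Proof of Theorem 1.4.* Suppose a stable system of level $r_0+|D|^2$ exists. Apply Lemma 4.2 repeatedly, each time conditioning and passing to the smaller variable set. After at most $|D|$ rounds we have a stable system on a nonempty set of variables with no values, which is impossible. For polynomial calculus, conclude by Lemma 3.3. ∎

We now prove Lemma 4.2. Assume that the system does not shrink. Call a variable *full* if it can take every value of $E$. Since $|D|\beta\le1/4$,

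$$\text{after any conditioning on at most $|D|$ variables, at least $3|U|/4$ variables are full.}\tag{1}$$

We obtain a contradiction from each way in which $E$ can fail to be a witness.

### 4.1 Refutation via Paths

Suppose $E$ is not null-constraining. By (1) and (D), each $R$ appears on some tuple of full variables. So every value occurs in every position of $R_E$. Hence every step maps nonempty sets to nonempty sets, and maps $E$ onto $E$.

Some sequence of $2^{|E|}$ steps fails to map some singleton onto $E$, so all its intermediate images are proper. Two of them coincide. This gives nonempty proper sets $B_0,\dots,B_t=B_0$, with $t\le2^{|D|}$, where a step $(R_j,i_j,i'_j)$ maps $B_j$ to $B_{j+1}$.

Form a digraph on the pairs $(v,j)$, with $v$ full and $j\in\mathbb Z_t$. Draw an arc $(v,j)\to(w,j+1)$ if an $R_j$-constraint inside $U$ has $v$ and $w$ in positions $i_j$ and $i'_j$. Conditioning on $u$ taking a value in $B_j$ confines $v$ to $B_{j'}$ whenever $(v,j')$ is reachable from $(u,j)$.

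If some node reaches $|U|/4$ nodes, then $|U|/(4t)\ge\beta|U|$ of them lie in one layer, and the system shrinks. Otherwise, a union of reachable sets gives a set $Y$ with no outgoing arc and $|U|/4\le|Y|\le|U|/2$. Some layer contains $|U|/(4t)$ nodes of $Y$, and the next layer contains at least $|U|/4$ nodes outside $Y$. By (D) an arc joins these two sets, a contradiction.

### 4.2 Refutation via Linear Algebra

Suppose $E$ is not free. Then there is a prime field over which the system is stable, together with $R$ and $f_1,\dots,f_k$ that violate Definition 1.1(2). Say $f_1$ is nonconstant. For a section $\phi$, put $g_i(v)=\sum_a\phi_v(a)f_i(a)$. Then $\sum_i g_i(v_i)=0$ on every $R$-constraint inside $U$.

We claim that $g_1$ is constant outside a set of at most $|U|/10$ variables.

- Over $\mathbb F_p$, let $t_i$ be a most popular value of $g_i$, for $i\ge2$. Apply (D) to the corresponding level sets and to $\{v:g_1(v)\ne-\sum_{i\ge2}t_i\}$.
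- Over $\mathbb Q$, let $t_i$ be a median of $g_i$. Apply (D) to the sets $\{g_i\ge t_i\}$ and $\{g_1>-\sum_{i\ge2}t_i\}$, and then again with the inequalities reversed.

Thus each section has $g_1(u)\ne g_1(v)$ for at most one fifth of the pairs $(u,v)\in U^2$.

Write $u\sim v$ if $g_1(u)=g_1(v)$ for every section. The sections form a vector space. Over $\mathbb F_p$, a random section separates each inequivalent pair with probability at least $1/2$. Over $\mathbb Q$, a generic section separates all of them. So at most two fifths of the pairs are inequivalent, and some class has at least $3|U|/5$ variables.

For $u\sim v$, stability gives $f_1(s_u)=f_1(s_v)$ for every $s\in\mathcal S(\{u,v\})$. Conditioning on one variable of the class therefore confines the whole class to a level set of $f_1$. The system shrinks, a contradiction.

### 4.3 Refutation via Independence

Suppose the system is SoS-stable. We show that $E$ is independently generated, which completes the proof of Lemma 4.2.

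**A core.** Let $c_0=\frac12(\alpha/2)^{k-1}\min_R\rho(R)$. Delete from $U$ the variables of degree above $d_0\Delta$. There are at most $|U|/4$ of them, since (D) bounds the number of constraints by $2\Delta n$. Then repeatedly delete any variable that, for some $(R,i)$, is in position $i$ of fewer than $c_0\Delta$ remaining $R$-constraints.

Suppose this deleted another $|U|/4$ variables. At that moment, a set $X$ of at least $|U|/(4k|\mathcal R|)$ variables would have been deleted for the same $(R,i)$. Then $X$ in position $i$, with the remaining variables in the other positions, would violate (D). So the process ends at a set $U_0$ with $|U_0|\ge|U|/2$.

**Persistent sets are large or absent.** For a persistent $B$, let $y_v$ indicate that $v\in U_0$ takes a value in $B$. Put $m_B=\frac1n\sum_{v\in U_0}y_v$. If $v$ takes the value $a\in B$, then each of at least $c_0\Delta$ constraints of type $(R_a,i_a)$ at $v$ contains another variable with $y_w=1$. Each of these facts involves a single constraint. So every pseudo-distribution satisfies

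$$c_0\Delta n\,\widetilde{\mathbb E}m_B\le\widetilde{\mathbb E}\,y^\top My\le\varepsilon\Delta n\,\widetilde{\mathbb E}m_B+k^2\Delta n\,\widetilde{\mathbb E}m_B^2,$$

where the second inequality is (S). Take $\varepsilon\le c_0/2$ and $\kappa=c_0/(2k^2)$. Conditioning a pseudo-distribution on a bounded number of variables gives another one. Therefore

$$\widetilde{\mathbb E}[g\,m_B^2]\ge\kappa\,\widetilde{\mathbb E}[g\,m_B]\tag{2}$$

for every nonnegative combination $g$ of indicators of assignments of bounded size.

**Reweighting.** By (1), we can successively fix variables of $U_0$ to each of the values in $E$. Take a pseudo-distribution that is a point mass on this assignment. It has $\widetilde{\mathbb E}\prod_B m_B>0$, where the product is over all persistent sets. Reweight it by this product. The result is a mixture of conditionings, and hence a pseudo-distribution. By (2), *every* further conditioning of it on boundedly many variables has $\widetilde{\mathbb E}m_B\ge\kappa$ for all persistent $B$.

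**Rounding.** Global correlation rounding [BRS11, RT12] gives a conditioning $\phi$, on $O_{\varepsilon,D}(1)$ variables, with

$$\mathbb E_{u,v\in U_0}\|\phi_{uv}-\phi_u\otimes\phi_v\|_1\le\varepsilon.$$

Put $\nu=\mathbb E_{v\in U_0}\phi_v$. Then $\nu(B)\ge\kappa$ for every persistent $B$.

Let $\mu_R$ be the average of $\phi$ over the $R$-constraints inside $U_0$. It is a distribution on $R_E$. Fix two positions, and consider the matrix that counts these constraints by their variables in those positions. By (D), it is within $\varepsilon\Delta n$ of a constant matrix in cut norm. Each $\phi_{uv}(a,b)$ is an inner product of two vectors of norm at most one. Grothendieck's inequality now shows that every two-coordinate marginal of $\mu_R$ is within $O(\varepsilon)$ of $\nu\otimes\nu$.

Neither $\kappa$ nor the implied constant depends on $\varepsilon$. By compactness, once $\varepsilon$ is small enough in terms of $(D,\mathcal R,\rho)$, there are exactly pairwise $\nu'$-independent distributions on the sets $R_E$, with $\nu'(B)\ge\kappa$ for all persistent $B$. Lemma 3.2(2) applies. ∎

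## 5 Lower Bounds

Fix a witness $E$, its length $\ell$, and the density $\Delta$. In this section all solutions take values in $E$. Fix $L\ge2\ell+2$. For the combined hierarchy, also require $L>2(1+kh)$. Assume that all cycles of length less than $\ell$ have solutions. Longer cycles have solutions because $E$ is null-constraining.

### 5.1 Closure

Let $K$ be a set of constraints and $W$ a set of variables. The following terms are relative to $(K,W)$.

- A variable is *loose* if it is outside $W$ and lies in exactly one constraint of $K$.
- A *leaf* is a constraint of $K$ with at most one variable that is not loose.
- A *thread* of length $m$ is a path $v_0,C_1,v_1,\dots,C_m,v_m$ of distinct variables and distinct constraints of $K$, with $v_{i-1},v_i\in C_i$. Its *inner* variables $v_1,\dots,v_{m-1}$ must be outside $W$ and lie in exactly two constraints of $K$. All variables of $C_i$ other than $v_{i-1},v_i$ must be loose.
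- An *arch* is a thread of length at least $L$ whose inner variables are all larger than both $v_0$ and $v_m$.

The set $K$ is *$W$-tight* if it has no leaf and no arch. Tightness is preserved when $W$ grows. We also use the following observation.

> $(\ast)$ A $W$-tight subset of $K$ contains no constraint of any leaf or arch of $(K,W)$.

Indeed, leaves and whole arches persist in a subset, while a subset containing only part of an arch has a leaf.

**Lemma 5.1.** *If $K_1$ is $W$-tight and $K_2$ is $(W\cup V(K_1))$-tight, then $K_1\cup K_2$ is $W$-tight.*

*Proof.* By $(\ast)$, a leaf or arch of the union avoids $K_1$. Its loose and inner variables then avoid $V(K_1)$. So it is a leaf or arch of $(K_2,W\cup V(K_1))$. ∎

The next lemma is proved in Appendix A.

**Lemma 5.2.** *There is $\gamma>0$ such that for every $\varepsilon>0$ there is $\eta>0$ for which the following hold whp, with $N=\gamma n$.*

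1. *Every $\emptyset$-tight set of at most $2N$ constraints is a disjoint union of cycles.*
2. *If $|U|\le\eta n$, then every $U$-tight set of at most $2N$ constraints has at most $\varepsilon n$ constraints.*
3. *If $|U|\le\eta n$, then at most $\varepsilon n$ constraints meet $U$.*

A set $T$ of variables is *closed* if every $T$-tight set $K$ with $|K|\le N$ has $V(K)\subseteq T$. Intersections of closed sets are closed, so each $U$ has a smallest closed superset $\operatorname{cl}(U)$. A closed set $A$ is *small* if $|\mathcal C[A]|\le N$.

**Lemma 5.3.** *Let $\varepsilon\le\gamma$ and $|U|\le\eta n$. Then $K_U=\mathcal C[\operatorname{cl}(U)]$ is $U$-tight, has at most $\varepsilon n$ constraints, and satisfies $\operatorname{cl}(U)=U\cup V(K_U)$. Moreover, $\operatorname{cl}(\emptyset)$ has a solution.*

*Proof.* Let $K$ be a largest $U$-tight set of size at most $N$, and put $T=U\cup V(K)$. Then $|K|\le\varepsilon n$. If $K'$ is $T$-tight and $|K'|\le N$, then $K\cup K'$ is $U$-tight. It therefore has size at most $\varepsilon n\le N$, and so $K'\subseteq K$.

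Hence $T$ is closed. Also $\mathcal C[T]=K$, because a single constraint inside $T$ is $T$-tight. Every closed superset of $U$ contains $T$. The last claim follows from Lemma 5.2(1). ∎

### 5.2 Pieces and Blocks

Let $A$ be a small closed set. Call a variable *private* if it lies in exactly one constraint of $\mathcal C[A]$. Leaves and arches of $A$ are those of $(\mathcal C[A],\emptyset)$. An arch is *minimal* if no proper subpath is an arch. A *piece* of $A$ is one of the following sets of variables:

- an isolated variable;
- all variables of a leaf except one, provided they are all private;
- all variables of a minimal arch except its two ends.

**Lemma 5.4.**

1. *For every piece $P$, the set $A\setminus P$ is closed, and every solution on it extends to $A$.*
2. *Every closed $T\subsetneq A$ is contained in $A\setminus P$ for some piece $P$.*
3. *Two minimal arches that share a constraint have the same set of constraints.*

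*Proof.* (1) An $(A\setminus P)$-tight set of size at most $N$ is $A$-tight, so it lies in $\mathcal C[A]$. By $(\ast)$ it avoids $P$. Solutions extend because $E$ is null-constraining and $L\ge\ell$.

(2) If $\mathcal C[A]$ is $T$-tight, then $A\setminus T$ consists of isolated variables. Otherwise $(\mathcal C[A],T)$ has a leaf or an arch. This gives a piece disjoint from $T$, after passing to a minimal arch if necessary.

(3) Suppose first that neither constraint set contains the other. Walk along the first arch from a shared constraint to an unshared one. The variable $y$ at which we leave the second arch is inner to the first arch and is an end of the second. Symmetrically, some $y'$ is inner to the second and is an end of the first. Then $y>y'$ and $y'>y$, a contradiction.

Now suppose that the constraints of the second arch form a proper subset of those of the first. Consider the corresponding subpath of the first arch. It has the same inner variables as the second arch. Each of its ends is an end of one of the two arches, so it is smaller than those inner variables. The subpath is therefore an arch, contradicting minimality. ∎

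By parts 1 and 2, a solution on a closed subset of $A$ always extends to $A$. In particular, every small closed set has a solution.

The *blocks* of $A$ are the constraint sets of minimal arches, the leaves that lie in no minimal arch, and the isolated variables. By part 3, distinct blocks share no constraint.

The *terminals* of a block are its non-private ends, or the non-private variable of a leaf block. An isolated variable has no terminals. The remaining variables of a block form its *interior*. Interior variables occur in no constraint outside their block, and each piece lies in the interior of exactly one block.

Fix values for the terminals of a block $B$. Let $X_B$ be the set of assignments to its interior that satisfy its constraints. For a piece $P$ of $B$, let $X_P$ be the set of assignments to the interior minus $P$ that satisfy the constraints of $B$ not meeting $P$. Let $Q_B$ be the module of families $(\psi_P)_P$, with $\psi_P\in\mathbb K^{X_P}$, in which any two measures have the same marginal on their common variables. In particular, they have the same mass.

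**Lemma 5.5.** *If $E$ is $\mathbb K$-free, then the marginal map $\mathbb K^{X_B}\to Q_B$ is onto.*

*Proof.* Suppose $B$ is an isolated variable, a leaf with a terminal, or an arch with two terminals. Then it has one piece, and the claim says that $X_B\ne\emptyset$. This holds because $E$ is null-constraining. If $B$ is a constraint with no terminal, the claim is Lemma 3.1. Two cases remain.

*An arch with one terminal.* Let $v_0$ be the terminal, so that $C_m$ is a leaf. One piece is $P_+=C_m\setminus\{v_{m-1}\}$. Every other piece leaves only a single end $z\in P_+$; call its measure $\psi_z$.

Lift $\psi_{P_+}$ to any measure on $X_B$, and subtract its marginals from the given family. We may now assume that $\psi_{P_+}=0$ and that each $\psi_z$ has mass zero. By Lemma 3.1, some measure on the tuples of $C_m$ has marginal $\psi_z$ at each such $z$ and marginal zero at all other variables.

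Extend each tuple to $C_1,\dots,C_{m-1}$ by a solution that depends only on the value of $v_{m-1}$. This is possible because $m-1\ge\ell$. The marginal of the resulting measure outside $P_+$ is a pushforward of the zero marginal at $v_{m-1}$. So it is zero, as required.

*An arch with no terminal.* There are two leaf pieces, $P_-\subseteq C_1$ and $P_+\subseteq C_m$. Every other piece leaves only a pair of ends $(y,z)\in P_-\times P_+$; call its measure $\psi_{yz}$.

Fix a rule that fills in each leaf from the value of its inner variable. Lift $\psi_{P_-}$, $\psi_{P_+}$ and their common marginal by this rule. The sum of the first two lifts, minus the third, has marginals $\psi_{P_-}$ and $\psi_{P_+}$. After subtracting it, we may assume that these two measures vanish. Then each $\psi_{yz}$ has both marginals zero, so it is a sum of products $\sigma\otimes\tau$ of measures of mass zero.

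For one such product, fix the value of $v_{\ell+1}$. Since $m\ge2\ell+2$, the previous construction applies to both halves of the arch. On the left it gives a measure with marginal $\sigma$ at $y$, marginal zero at the other variables of $P_-$, and marginal zero outside $P_-$. On the right it gives the analogous measure for $\tau$ and $z$. Their product has marginal $\sigma\otimes\tau$ at $(y,z)$ and contributes zero for every other piece. Summing these products proves the claim. ∎

### 5.3 The Extension Theorem

For $d\le\eta n$, let $\mathcal L_d$ be the family of closed sets contained in $\operatorname{cl}(U)$ for some $U$ with $|U|\le d$. A subfamily is *downward closed* if it contains all closed subsets of its members. A *design* on such a subfamily gives each member $A$ a measure $\phi_A$ on the solutions on $A$, consistently with marginals.

**Theorem 5.6.** *Suppose $E$ is null-constraining and $\mathbb K$-free. Then every design on a nonempty downward closed subfamily of $\mathcal L_d$ extends to $\mathcal L_d$.*

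*Proof.* Add the missing sets in order of size. Let $A$ be the next one. By Lemma 5.4, it suffices to find $\phi_A$ with marginal $\phi_{A\setminus P}$ for every piece $P$.

Let $A_0$ be $A$ with all block interiors removed. We treat each solution on $A_0$ separately. Its extensions to $A$ form the set $\prod_B X_B$, so we seek an element of $\bigotimes_B M_B$, where $M_B=\mathbb K^{X_B}$.

For a block $B$, the measures $\phi_{A\setminus P}$, over its pieces $P$, together form an element

$$\phi^B\in Q_B\otimes\bigotimes_{B'\ne B}M_{B'}.$$

This uses consistency on $A\setminus(P\cup P')$, which is an intersection of closed sets. For the same reason, $\phi^B$ and $\phi^{B'}$ have the same image in $Q_B\otimes Q_{B'}\otimes\bigotimes_{B''\ne B,B'}M_{B''}$. Equality there can be tested on pairs of pieces, since all the modules are free.

Each $Q_B$ is free, being a submodule of a free module over a field or $\mathbb Z$. By Lemma 5.5 we can therefore write $M_B=Q_B\oplus N_B$, where $N_B$ is the kernel of the marginal map. Then

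$$\bigotimes_B M_B=\bigoplus_{\mathcal J}\ \Big(\bigotimes_{B\in\mathcal J}Q_B\Big)\otimes\Big(\bigotimes_{B\notin\mathcal J}N_B\Big),$$

where $\mathcal J$ ranges over sets of blocks. The element $\phi^B$ prescribes exactly the components with $B\in\mathcal J$, and any two prescriptions agree where both apply. Use these components, and set the component for $\mathcal J=\emptyset$ to zero. ∎

### 5.4 Polynomial Calculus and Cohomological Consistency

*Proof of Theorem 1.2 for polynomial calculus.* Take $\mathbb K=\mathbb F$ and $d=\lfloor\eta n\rfloor$. A design on $\mathcal L_d$ defines a functional on polynomials of degree at most $d$: evaluate each monomial on the closure of its variables. Call a polynomial *null* if every design sends it to zero.

The axioms are null, and so are linear combinations of null polynomials. The polynomial $1$ is not null, because a point mass on $\operatorname{cl}(\emptyset)$ extends to a design.

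Let $f$ be null of degree at most $d-1$, and let $\phi$ be a design on $\mathcal L_d$. The formula

$$\psi_A(g)=\phi_{\operatorname{cl}(A\cup\{v\})}(x_{v,a}\,g)$$

defines a design on $\mathcal L_{d-1}$. By Theorem 5.6 it extends to $\mathcal L_d$. Hence $\phi(x_{v,a}f)=\psi(f)=0$, and $x_{v,a}f$ is null. Every line of a degree-$d$ derivation is thus null, so there is no degree-$d$ refutation. ∎

*Proof of Theorem 1.2 for cohomological consistency.* For $|U|\le\eta n$, define

$$\mathcal S(U)=\{\hat s|_U:\hat s\text{ is a solution on }\operatorname{cl}(U)\}.\tag{3}$$

This is a local system. Given $\hat s$, take the point masses at its restrictions to the closed subsets of $\operatorname{cl}(U)$. Extend them by Theorem 5.6 with $\mathbb K=\mathbb Z$. The marginals of $\phi_{\operatorname{cl}(W)}$ on the sets $W$ form a $\mathbb Z$-section that is a point mass at $\hat s|_U$. ∎

### 5.5 Sum-of-Squares

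Suppose now that $E$ is also independently generated. To finish the proof of Theorem 1.2, we show that the system (3), truncated to a level $r=cn$, is SoS-stable.

Define the *excess* $\operatorname{ex}(K/W)=(k-1)|K|-|V(K)\setminus W|$. Let $d(C)$ count the variables of $C$ that are not loose, and let $d(v)$ count the constraints of $K$ containing $v$. Let $\iota$ count the incidences between $K$ and $W$. Counting incidences gives

$$2\operatorname{ex}(K/W)=\sum_{C\in K}(d(C)-2)+\sum_{v\in V(K)\setminus W,\ d(v)\ge2}(d(v)-2)+\iota.\tag{4}$$

If $T$ is closed, $|K|\le N$, and $K\cap\mathcal C[T]=\emptyset$, then

$$\operatorname{ex}(K/T)\le|K|/L.\tag{5}$$

Indeed, such a $K$ can be dismantled by removing leaves and arches. Removing a leaf does not lower the excess, and removing an arch lowers it by at most one.

Say that $K$ *peels* over $W$ if it can be ordered so that each constraint has at most two variables lying in $W$ or in earlier constraints. If it does not peel, some nonempty $K'\subseteq K$ has $d(C)\ge3$ for all $C\in K'$. By (4), such a set satisfies

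$$2\operatorname{ex}(K'/W)\ge|K'|+\iota.\tag{6}$$

**Moving from a local solution into $\operatorname{supp}\nu$.** Fix $|U|\le r$ and a solution $\hat s$ on $T=\operatorname{cl}(U)$. Let $T_1$ be the set of variables within distance $h$ of $T$. Let $K_1$ consist of $\mathcal C[T]$ and all constraints containing a variable at distance less than $h$ from $T$.

By Lemmas 5.2(3) and 5.3, we can choose $c$ so that $\operatorname{cl}(T_1\cup W)$ has at most $N/(1+kh)$ constraints whenever $|W|\le r$. All sets below lie inside such closures.

List $K_1\setminus\mathcal C[T]$ in order of distance from $T$. Each constraint has exactly one variable lying in $T$ or in earlier constraints. Otherwise, the first exception and two paths back to $T$ would form a set of at most $2h+1<L$ constraints with positive excess, contradicting (5).

These constraints therefore form a forest hanging from $T$. Using the chain in Definition 1.1(3), extend $\hat s$ to satisfy $K_1$, giving each variable at distance $j$ a value in $E_{h-j}$. A constraint outside $K_1$ now meets $T_1$ only in variables whose values lie in $E_0$.

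**Local distributions.** Let $f_C$ be the density, with respect to $\nu^{\otimes k}$, of the pairwise independent distribution for the relation of $C$. For a closed $A\supseteq T_1$, define

$$\mu_A(y)=\mathbf 1[y|_{T_1}=\hat s]\prod_{v\in A\setminus T_1}\nu(y_v)\prod_{C\in\mathcal C[A]\setminus K_1}f_C(y).$$

This is the distribution of [CDX26], with $T_1$ pinned. It is supported on solutions. By pairwise independence, $f_C$ averages to one when any two of its arguments are fixed in $E_0$. Hence a set of constraints that peels can be summed out in reverse order.

First, $\mathcal C[A]\setminus K_1$ peels over $T_1$, so $\mu_A$ has mass one. If it did not, take $K'$ as in (6), and add the paths from its variables in $T_1$ back to $T$. This gives at most $(1+kh)|K'|$ constraints whose excess over $T$ is at least $|K'|/2$. That contradicts (5), since $L>2(1+kh)$.

Second, let $A,B\supseteq T_1$ be closed subsets of a closed set $A'$. We claim that $\mathcal C[A']\setminus(\mathcal C[A]\cup\mathcal C[B])$ peels over $A\cup B$. Otherwise (6) gives a set $K'$ with

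$$\operatorname{ex}(K'/A)+\operatorname{ex}(K'/B)\ge2\operatorname{ex}(K'/A\cup B)-\iota\ge|K'|,$$

which again contradicts (5).

Taking $A=B$ shows that the distributions $\mu_A$ are consistent. In general, the marginal of $\mu_{A'}$ on $A\cup B$ is a function of $y|_A$ times a function of $y|_B$. Thus

$$y|_A\text{ and }y|_B\text{ are conditionally independent given }y|_{A\cap B}.\tag{7}$$

**Positivity.** Let $\phi_W$ be the marginal of $\mu_{\operatorname{cl}(T_1\cup W)}$ on $W$. This is a nonnegative section of (3), and $\phi_U=\delta_{\hat s|_U}$.

For each closed $A$ with $T_1\subseteq A\subseteq\operatorname{cl}(T_1\cup W)$ for some $|W|\le r/2$, define $H_A\subseteq L^2(\mu_A)$ as follows. It is the orthogonal complement of the span of the spaces $L^2(\mu_{A'})$, over closed $A'$ with $T_1\subseteq A'\subsetneq A$. By induction, every function on $A$ is almost surely a sum of elements of the spaces $H_{A'}$ with $A'\subseteq A$.

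Take $g\in H_A$ and $g'\in H_B$ with $A\ne B$, say $A\not\subseteq B$. By (7), the conditional expectation of $g'$ given $y|_A$ depends only on the closed set $A\cap B\subsetneq A$. Hence $\mathbb E[gg']=0$.

Now let $f=\sum_W f_W$, with $|W|\le r/2$. Decompose each $f_W$ as $\sum_A g_{W,A}$, with $g_{W,A}\in H_A$. Evaluating each product $f_Wf_{W'}$ on $\operatorname{cl}(T_1\cup W\cup W')$ gives

$$\widetilde{\mathbb E}f^2=\sum_A\Big\|\sum_W g_{W,A}\Big\|_{L^2(\mu_A)}^2\ge0.$$

So (3) is SoS-stable. It is $\mathbb Z$-stable by Section 5.4, and Theorem 1.2 follows. ∎

## A Random Hypergraph Estimates

### A.1 Proof of Lemma 4.1

The count in (D) is a sum of independent indicators. It deviates by $\varepsilon\Delta n$ from the stated value with probability $\exp(-\Omega(\varepsilon^2\Delta n))$. For large $\Delta$, a union bound over the $2^{kn}$ choices of sets proves (D).

For (S) we use [BL06, Lemma 3.3]. Suppose a symmetric matrix $Z$ has rows of $\ell_1$-norm at most $d$ and diagonal entries $O(\theta)$, and satisfies $|1_X^\top Z1_Y|\le\theta\sqrt{|X||Y|}$ for all disjoint $X,Y$. Then $\|Z\|=O(\theta(1+\log(d/\theta)))$.

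Our matrix has $d=O(\Delta)$. Fix a small $\tau$, and let $|X|\le|Y|$. We check the hypothesis with $\theta=O(\tau\Delta)$.

- If $|X|\le\tau^2|Y|$, use the bound $d|X|$.
- If $|X|>\tau^2|Y|$ and $|Y|\ge\tau^2n$, use (D) with an error much smaller than $\tau^4$.
- Otherwise, $z=|X\cup Y|\le2\tau^2n$. The expected number of constraints with two variables in $X\cup Y$ is at most $k^2\Delta z^2/n$. It exceeds $j=20k^2\tau^2\Delta z$ with probability at most $(ez/(20\tau^2n))^j$. For large $\Delta$, a union bound over the $(en/z)^z$ sets of each size shows that whp this never happens. Hence $|1_X^\top Z1_Y|=O(\tau^2\Delta|Y|)=O(\tau\Delta\sqrt{|X||Y|})$.

So $\|Z\|=O(\tau\log(1/\tau))\Delta$. Take $\tau$ small. ∎

### A.2 Proof of Lemma 5.2

For part 3, a fixed $U$ meets $\varepsilon n$ constraints with probability at most $(ek\eta\Delta/\varepsilon)^{\varepsilon n}$. Take $\eta$ small and use a union bound.

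For parts 1 and 2, consider pairs $(K,W)$ with $W\subseteq V(K)$. Assume that $K$ has no leaf, and that no component of $K$ is a cycle disjoint from $W$. Put

$$s=|K|,\quad t=|V(K)|,\quad w=|W|,\quad z=(k-1)s-t,\quad x=\operatorname{ex}(K/W)=z+w.$$

Since $t\le ks$, the expected number of such pairs with given $s,t,w$ is at most

$$\binom nt\binom{\binom tk}{s}\Big(\frac{\Delta n}{\binom nk}\Big)^s2^t\le\Gamma^s(t/n)^z,$$

for a constant $\Gamma=\Gamma(k,\Delta)$. By symmetry, the fraction of them that are tight is at most the largest probability that a fixed pair is tight after a uniformly random reordering of its variables. We bound this probability.

Mark a constraint if $d(C)\ge3$, if it meets $W$, or if it contains a variable of degree at least three. By (4), at most $6x$ constraints are marked. The unmarked constraints form at most $3kx$ threads. For any $b\geq2$, these contain at least $s/b-6kx$ runs of $b$ constraints, with disjoint sets of inner variables. The relative orders on these sets are independent.

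Suppose a run contains no arch. Start at its smallest inner variable, and repeatedly move to the smallest inner variable further to the right. Everything skipped by a move is larger than both ends of that move, so each move has length less than $L$. The same holds to the left. Thus the run contains a monotone subsequence of length $j\ge(b-2)/(2L)$. This has probability at most $2^b/j!$, which is below $(4\Gamma)^{-b}$ for a large constant $b$.

The expected number of tight pairs with given $s,t,w$ is therefore at most

$$4^{-s}\Lambda^{z+w}(t/n)^z,\qquad\text{where }\Lambda=(4\Gamma)^{6kb}.\tag{8}$$

Choose $\gamma=1/(4k\Lambda)$. Then $\Lambda t/n\le1/2$ whenever $s\le2N$.

For part 1, a connected $\emptyset$-tight set that is not a cycle has $w=0$ and $z\ge1$. Summing (8) over $s$ and $z\ge1$ gives $O(1/n)$.

For part 2, note that a cycle component of length at least $2L$ that avoids $W$ has an arch between its two smallest joining variables. Whp only $o(n)$ variables lie on shorter cycles. Add these variables to $U$. A tight set remains tight, and it now gives a pair as above with $w\le2\eta n$.

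If $z\ge0$, then (8) is at most $4^{-s}\Lambda^w$. If $z<0$, then $-z\le w\le t$, and (8) is at most $4^{-s}(\Lambda n/w)^w$. In both cases it is at most $4^{-s}(\Lambda/2\eta)^{2\eta n}$ for small $\eta$. For $s\ge\varepsilon n$ and sufficiently small $\eta$, this is at most $2^{-\varepsilon n}$. There are only polynomially many triples $(s,t,w)$. ∎

## B Examples

**Proof of Corollary 1.3.**

(1) Let $E$ be a nonbipartite component of $G$. Any two of its vertices are joined by walks of every sufficiently large length, so $E$ is null-constraining. If $f_1(a)+f_2(b)=0$ on all edges, then each $f_i$ is constant along walks of even length, and hence constant. So $E$ is free over every field. For large $\Delta$, a random graph whp has chromatic number greater than $|V(H)|$. With probability bounded away from zero it also has no cycle shorter than $\ell$. Apply Theorem 1.2.

(2) The two relations are the level sets of the predicate. The uniform distribution on each is pairwise uniform, so $h=0$ and $\ell=1$. Suppose $\sum_i f_i(x_i)=0$ on a level set. Each of $x_4,x_5$ can be flipped when the other is zero, so $f_4$ and $f_5$ are constant. The triple $(x_1,x_2,x_3)$ takes all eight values, so $f_1,f_2,f_3$ are constant as well.

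(3) On the whole group, each relation supports a pairwise uniform distribution. If $f_1(x)+f_2(y)+f_3(z)=0$ whenever $xyz=g$, then $f_1(x)+f_2(y)$ depends only on $xy$. So $f_1-f_1(1)$ is a homomorphism to an abelian group. For a perfect group it is trivial, and all three functions are constant.

A group that is not perfect has a nontrivial homomorphism to some $\mathbb F_p$. This homomorphism must be constant on any $\mathbb Z$-free subdomain $E$. Then $R_E$ is empty for some right-hand side, so there is no witness, and Theorem 1.4 applies. ∎

**The chain in Definition 1.1(3) is needed.** Let $D=\{0,1,*\}$. For $b\in\{0,1\}$, let $R_b$ contain the Boolean triples of parity $b$ and all triples with exactly one $*$. The subdomain $\{0,1\}$ is not free. No pairwise independent distribution gives $*$ positive mass, because no tuple contains it twice. Yet $D$ is $\mathbb Z$-free, and it is independently generated with $E_0=\{0,1\}$ and $h=1$. So this CSP is hard for the combined hierarchy, although no free subdomain carries pairwise independent distributions of full support.
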